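\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand\E{\mathbb E}
\newcommand\Z{\mathbb Z}
\newcommand\F{\mathbb F}
\newcommand\D{\mathcal D}
\newcommand\cM{\mathcal M}
\newcommand\cE{\mathcal E}
\newcommand\cN{\mathcal N}
\newcommand\cR{\mathcal R}
\newcommand\cS{\mathcal S}
\newcommand\eps{\varepsilon}
\newcommand\la{\lessapprox}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Correlations over short ranges of shifts]{Correlations of the von Mangoldt and higher divisor functions over $X^{1/10+\eps}$ shifts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the expected asymptotics for the sums of $\Lambda(n)\Lambda(n+h)$, $d_k(n)d_l(n+h)$ and $\Lambda(n)d_k(n+h)$ over $X<n\le 2X$, saving any power of $\log X$, for almost all $h$ in a range of length $X^{1/10+\eps}$. The same holds for Goldbach's problem. Matom\"aki, Radziwi\l\l\ and Tao had the exponent $8/33$. We also obtain the prime number theorem in almost all intervals of length $X^{1/10+\eps}$, where Guth and Maynard had $2/15$.

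The main step reduces a Type II mean value to the expansion of a sparse graph on the primes. We prove this expansion by an amplified fourth moment, which leads to counting integer points on a family of quadrics.
\end{abstract}
\maketitle

\section{Introduction}

We consider the sums
\[
\sum_{X<n\le2X}\Lambda(n)\Lambda(n+h),\quad \sum_{X<n\le2X}d_k(n)d_l(n+h),\quad \sum_{X<n\le2X}\Lambda(n)d_k(n+h),\quad \sum_n\Lambda(n)\Lambda(N-n)
\]
for fixed $k,l\ge2$. For $h\ne0$ their conjectured main terms are
\[
\mathfrak S(h)X,\qquad P_{k,l,h}(\log X)X,\qquad Q_{k,h}(\log X)X,\qquad \mathfrak S(N)N.
\]
Here $\mathfrak S$ is the Hardy--Littlewood singular series, and $P_{k,l,h}$, $Q_{k,h}$ are the polynomials of degrees $k+l-2$ and $k-1$ in \cite[Conjecture 1.1]{MRT}. The problem is to confirm these predictions for almost all $h$, or $N$, in as short a range as possible.

\subsection{Prior results}
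For the sums involving only primes, Mikawa \cite{Mi} and Perelli and Pintz \cite{PP} treated ranges of length $H\ge X^{1/3+\eps}$. Baier, Browning, Marasingha and Zhao \cite{BBMZ} did the same for $d_3(n)d_3(n+h)$. Matom\"aki, Radziwi\l\l\ and Tao \cite{MRT} reached $H\ge X^{8/33+\eps}$ for all four sums, saving any power of $\log X$. We know of no smaller exponent in the literature.

More is known for the divisor sums if one asks only for the leading term. Then $H$ may be a power of $\log X$ \cite{MRT2}, and Walsh \cite{Wa} has recently treated $d_k(n)d_l(n+h)$ for each fixed $h$.

As noted in \cite{MRT}, the asymptotic for prime pairs for almost all $|h|\le H$ implies the prime number theorem in almost all intervals of length $H$. The latter follows for $H\ge X^{1/6+\eps}$ from Huxley's density theorem \cite{Hu}, and for $H\ge X^{2/15+\eps}$ from the work of Guth and Maynard \cite{GM}. In shorter intervals, sieve methods give lower bounds; see \cite{Li}.

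\subsection{New results}

\begin{theorem}[Averaged correlations]\label{main}
Fix $A>0$, $0<\eps<1/4$ and $k,l\ge2$. Let $X^{1/10+\eps}\le H\le X^{1-\eps}$ and $0\le h_0\le X^{1-\eps}$. For all but $O(H\log^{-A}X)$ integers $h$ with $|h-h_0|\le H$ we have
\begin{align*}
\textup{(i)}\qquad \sum_{X<n\le2X}\Lambda(n)\Lambda(n+h)&=\mathfrak S(h)X+O(X\log^{-A}X),\\
\textup{(ii)}\qquad \sum_{X<n\le2X}d_k(n)d_l(n+h)&=P_{k,l,h}(\log X)X+O(X\log^{-A}X),\\
\textup{(iii)}\qquad \sum_{X<n\le2X}\Lambda(n)d_k(n+h)&=Q_{k,h}(\log X)X+O(X\log^{-A}X).
\end{align*}
For all but $O(H\log^{-A}X)$ integers $N\in[X,X+H]$ we have
\[
\textup{(iv)}\qquad \sum_n\Lambda(n)\Lambda(N-n)=\mathfrak S(N)N+O(X\log^{-A}X).
\]
\end{theorem}

\begin{corollary}[Primes in almost all short intervals]\label{short}
For $A,\eps,H$ as above,
\[
\int_X^{2X}\Big|\sum_{x<n\le x+H}\Lambda(n)-H\Big|^2dx\ll H^2X\log^{-A}X.
\]
\end{corollary}

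The results are unconditional. As in \cite{MRT}, Siegel's theorem makes some constants ineffective.

We now outline the proof. The circle method, set up as in \cite{MRT}, asks for mean squares of exponential sums over arcs of length about $1/H$. Away from rationals with small denominator, we view $mn-m'n'$ as the determinant of the vectors $(m,n')$ and $(m',n)$. These vectors have the same shape whatever the sizes of $m$ and $n$, so essentially every Type II sum can be handled.

Near rationals with small denominator we need the mean square, up to height $X/H$, of a product of two Dirichlet polynomials. One of them is supported on primes of size $M\ll X^{1/3}$. In the critical case $M=X^{1/3}$, the exponents $1/6$ and $2/15$ correspond to $M=H^2$ and $M=H^{5/2}$. We reach $M=H^{10/3-\eps}$.

After Cauchy--Schwarz in the long variable $n$, we group the terms $(n,m,m')$ by the value of $n/(mm')$, and approximate this value by fractions $a/q$ with $q$ prime. This produces a graph of degree about $H$ on the primes of size $M$, in which $m,m'$ are adjacent when $amm'$ has a small residue modulo $q$. It suffices to show that most of these graphs are expanders. The graphs belonging to $ap$, for many small primes $p$, fit inside one larger graph. So a failure of expansion would give that graph many large eigenvalues, and we exclude this by counting four-cycles.

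Several ingredients are borrowed.
\begin{itemize}
\item We recall the above pairing of variables from OpenAI's preprints on shifted primes \cite{OAI}, and claim no credit for it.
\item Ramar\'e's identity is used as in \cite{MR}.
\item The overlapping rational approximations come from Jutila's circle method \cite{Ju}, and the passage to local graphs is in the spirit of Garland \cite{Ga}.
\item Traces of matrix powers are central in \cite{GM}. Lengthening a variable by a prime factor is a familiar device for large values; see \cite{HB}.
\item We slice quadrics by planes as Browning and Heath-Brown do in \cite{BHB}.
\end{itemize}

\begin{remark}
One expects Theorem \ref{main} to hold for all $H\ge X^\eps$, and we have not proved this. Our exponent $1/10$ is one third of the exponent $3/10$ in \eqref{par}, and the loss lies entirely in the expansion estimate, Proposition \ref{expand}.
\end{remark}

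\section{Notation and preliminaries}

We take $X$ large and write $e(x)=e^{2\pi ix}$,
\[
S_f(\theta)=\sum_nf(n)e(\theta n),\qquad \D[f](s)=\sum_nf(n)n^{-s}.
\]
Implied constants may depend on $\eps,k,l$ and on fixed exponents such as $A,B$. The exponent in $\log^{O(1)}X$ depends only on $k,l$ unless indicated. The symbol $\E$ denotes a uniform average, and $\|x\|$ for real $x$ is the distance to $\Z$.

We call $f$ \emph{divisor-bounded} if $f(n)\ll(d_2(n)\log X)^{O(1)}$. In that case $\sum_{n\le N}|f(n)|^4\ll N\log^{O(1)}X$ for $N\ll X$. We call $f$ \emph{negligible} if $\|f\|_2^2\ll X\log^{-A}X$ for every $A$. Put $z=\exp(\log^{3/4}X)$.

\subsection{Mean values and character sums}

\begin{lemma}\label{known}
Let $\chi$ be a Dirichlet character of modulus at most $\log^BX$.
\begin{enumerate}
\item[(i)] If $f$ is supported on $n\asymp N$, then $\int_{T_0}^{T_0+T}|\D[f](\frac12+it)|^2dt\ll(1+T/N)\|f\|_2^2$.
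\item[(ii)] We have $\sum_{q\le Q}\sum_{\chi'}|\sum_{n\le N}c_n\chi'(n)|^2\ll(Q^2+N)\sum_n|c_n|^2$, where $\chi'$ runs over the primitive characters modulo $q$.
\item[(iii)] For $1\le T\le X$ and $M\ll X$,
\[
\int_{T\le|t|\le2T}|\D[\chi1_{(M,2M]}](\tfrac12+it)|^4dt\ll T(1+M^2/T^4)\log^{O_B(1)}X.
\]
\item[(iv)] For every $A$ there is $C=C(A,B)$ such that $\sum_{p\in I}\chi(p)p^{-1-it}\ll\log^{-A}X$ whenever $I\subset(M,2M]$ is an interval, $z\le M\le X$ and $\log^CX\le|t|\le X^2$.
\end{enumerate}
\end{lemma}

For (i) and (ii) see \cite[Theorems 9.1 and 7.13]{IK}. Part (iii) is \cite[Corollary 2.12]{MRT}. Part (iv) follows from the Vinogradov--Korobov zero-free region; see the proof of \cite[Lemma 2.7]{MRT}.

\subsection{Lattice points}

\begin{lemma}\label{lat}
\begin{enumerate}
\item[(i)] Let $\Gamma$ be a planar lattice of determinant $d$, and $\Omega$ a symmetric convex body of area $V$. Either $\Gamma\cap\Omega$ lies on a line through the origin, or it has $O(V/d)$ points. In particular it has $O(1+V/d)$ pairwise non-proportional points. If the shortest nonzero vector of $\Gamma$ has length $\lambda$, then $\Gamma$ has $O(E/\lambda+E^2/d)$ nonzero points of length at most $E$.
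\item[(ii)] For $E,G\ge1$ and $\delta>0$, there are $O_\delta((EG)^{2+\delta})$ pairs of nonzero orthogonal vectors $\mathbf r,\mathbf g\in\Z^3$ with $|\mathbf r|\le E$ and $|\mathbf g|\le G$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is the standard consequence of Minkowski's second theorem. In (ii), if some $r_ig_i\ne0$, choose the other four coordinates and use the divisor bound. There are $O(E^2G+EG^2)$ remaining pairs.
\end{proof}

\subsection{A combinatorial decomposition}
We need the short variable in our Type II sums to be prime.

\begin{lemma}\label{decomp}
Let $f=\Lambda1_{(X,2X]}$ or $d_k1_{(X,2X]}$, and let $q_0\le\log^BX$. Let $\varpi(n)=1_{(X/q_0,2X/q_0]}(n)$, multiplied by $\log(q_0n)$ in the first case. Then $f(q_0\cdot)$ is the sum of a negligible function and $O(\log^3X)$ functions $\varpi\tilde f$. Each $\tilde f$ is supported on $n\asymp X/q_0$ and has one of the following forms.
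\begin{itemize}
\item[(Type $d_2$)] $\tilde f=\alpha*1_{(M_1,2M_1]}*1_{(M_2,2M_2]}$, where $1/2\le M_1\le M_2$, and $\alpha$ is divisor-bounded and supported on $(N,2N]$ with $1/2\le N\le X^{1/20}$.
\item[(Type II)] $\tilde f=\alpha*\beta$, where $\alpha$ is the indicator of the primes in a subinterval of $(M,2M]$ with $z\le M\le2X^{1/3}$, and $\beta$ is divisor-bounded and supported on $(N,2N]$.
\end{itemize}
\end{lemma}

\begin{proof}
For $j\in\Z$, let $\kappa_j$ and $\tau_j$ have Dirichlet series $\prod_{p\le z}(1-p^{-s})^{-j}$ and $\prod_{p>z}(1-p^{-s})^{-j}$. Let $\mathcal P$ be the set of primes in $(z,(2X)^{1/3}]$, and let $\omega(n)$ count the elements of $\mathcal P$ dividing $n$. Take $(g,i)=(d_k,k)$ or $(\Lambda/\log,0)$, and put $F_j=\kappa_i*\tau_j$.

An integer $n\le2X$ with $\omega(n)=0$ has at most two prime factors above $z$, counted with multiplicity. Expand the $k$th power, or the logarithm, of $\D[\tau_1]$ in powers of $\D[\tau_1]-1$, and keep the terms of degree at most two. This gives constants $c_0,c_1,c_2$ with $g(n)=\sum_jc_jF_j(n)$ for all such $n$, except for powers of primes $p\le z$ in the case of $\Lambda$. On $(X,2X]$, the function $\Lambda1_{\omega\ge1}$ is supported on proper prime powers. Also $d_k=F_k$ when $i=k$. So it suffices to decompose $F_j$ for $0\le j\le2$, and $F_j1_{\omega\ge1}$ for $0\le j\le\max(k,2)$.

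Since $q_0<z$, Ramar\'e's identity gives
\[
F_j(q_0n)1_{\omega(n)\ge1}=j\sum_{n=pr,\ p\in\mathcal P}\frac{F_j(q_0r)}{1+\omega(r)}
\]
unless $p^2\mid n$ for some $p\in\mathcal P$. The exceptions have density $O(1/z)$, so they are negligible by Cauchy--Schwarz. Dyadic decomposition now gives Type II functions.

Next, $F_j(q_0\cdot)=\kappa*d_j$, where $d_0=1_{\{1\}}$, $d_1=1$, and $\kappa=\kappa_i(q_0\cdot)*\kappa_{-j}$ is divisor-bounded and supported on $z$-smooth numbers. By Rankin's trick, the sum of $1/s$ over $z$-smooth $s>X^{1/20}$ is $O(\exp(-\log^{1/5}X))$. Hence truncating $\kappa$ at $X^{1/20}$ causes a negligible error. Dyadic decomposition gives Type $d_2$ functions, with $M_1=1/2$ when $j=1$. The term $j=0$ disappears.
\end{proof}

\section{Applying the circle method}

By subdividing the range of shifts, we may assume that $\eps$ is small and $H=X^{1/10+\eps}$. Let $\mathfrak M$ consist of the $\theta\in\mathbb R/\Z$ within $X^{-1}\log^{B'}X$ of a rational with denominator at most $\log^BX$. Let $\mathfrak m$ be its complement.

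We quote two facts from \cite[Section 3]{MRT}. First, if $B$ is large in terms of $A$, and $B'$ is large in terms of $A,B$, then $\mathfrak M$ contributes the expected main term to each of the four sums. The error is $O(d_2(h)^{O(1)}X\log^{O(1)-A}X)$, with $N$ in place of $h$ in the fourth sum. Second, for finitely supported $f,g$,
\[
\sum_{|h-h_0|\le H}\Big|\int_{\mathfrak m}S_f(\theta)\overline{S_g(\theta)}e(\theta h)\,d\theta\Big|^2\ll H\|f\|_2\|g\|_2^2\,\sup_{\theta_0}I_f(\theta_0)^{1/2},
\]
where
\[
I_f(\theta_0)=\int_{\theta\in\mathfrak m,\ |\theta-\theta_0|\le1/H}|S_f(\theta)|^2d\theta.
\]
As in \cite[Corollary 3.2]{MRT} and the deduction that follows it, Chebyshev's inequality reduces Theorem \ref{main} to
\begin{equation}\label{goal}
I_f(\theta_0)\ll X\log^{-A}X.
\end{equation}
This is required for every $A$, for $B$ and then $B'$ sufficiently large, and for $f=\Lambda1_{(X,2X]}$, $d_k1_{(X,2X]}$ and $\Lambda1_{[1,X]}$.

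\begin{proposition}[Minor arc estimate]\label{minor}
Let $f=\Lambda1_{(X,2X]}$ or $d_k1_{(X,2X]}$, let $A>0$, and let $(a,q)=1$.
\begin{enumerate}
\item[(i)] Let $B$ be large in terms of $A,k$. Suppose that $X^{1/10}\le H\le X^{1/2}$, $\log^BX\le W\le\log^{2B}X$, $W<q\le H/W$ and $|\theta_0-a/q|\le W/(qH)$. Then
\[
\int_{|\theta-\theta_0|\le1/H}|S_f(\theta)|^2d\theta\ll X\log^{-A}X.
\]
\item[(ii)] Let $B>0$ and $q\le\log^BX$, and let $B'$ be large in terms of $A,B,k$. Then
\[
\int_{X^{-1}\log^{B'}X\le|\theta|\le X^{-1/10-\eps/2}}|S_f(a/q+\theta)|^2d\theta\ll X\log^{-A}X.
\]
\end{enumerate}
\end{proposition}

To deduce \eqref{goal}, take $W=\log^BX$. Dirichlet's theorem gives $q\le H/W$ with $|\theta_0-a/q|\le W/(qH)$. Use (i) if $q>W$, and (ii) otherwise. For $\Lambda1_{[1,X]}$, discard $n\le X\log^{-A-2}X$ by Plancherel's identity, and apply the proposition to each remaining dyadic block.

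For Corollary \ref{short}, we may take $H$ to be an integer. With $F=(\Lambda-1)1_{(X,2X]}$, the integral in question is
\[
\ll\int_{-1/2}^{1/2}|S_F(\theta)|^2\min(H,|\theta|^{-1})^2d\theta+H^3X^{o(1)}.
\]
For $|\theta|\le X^{-1}\log^{B'}X$ use the prime number theorem. From there up to $X^{-1/10-\eps/2}$, use (ii) with $q=1$ and the bound $\sum_{X<n\le2X}e(\theta n)\ll1/|\theta|$. Beyond that, use Plancherel's identity.

It remains to prove Proposition \ref{minor}.

\section{Large denominators}

\begin{lemma}\label{det}
Let $D$ be large, $D\le M\le N$, $MN\asymp X$ and $H\le X$. Let $\alpha,\beta$ be divisor-bounded and supported on $m\asymp M$ and $n\asymp N$ respectively. Suppose that $|\theta_0-a/q|\le q^{-2}$, $(a,q)=1$ and $D\le q\le H/D$. For any fixed smooth $V$ supported on $[-1,1]$,
\[
\sum_hV(h/H)e(\theta_0h)\sum_{mn-m'n'=h}\alpha(m)\beta(n)\overline{\alpha(m')\beta(n')}\ll HXD^{-1/4}\log^{O(1)}X.
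\]
\end{lemma}

\begin{proof}
Put $u=(m,n')$, $v=(m',n)$ and $F(u)=\alpha(m)\overline{\beta(n')}$. Then $h=\det(u,v)$, and the coefficient is $F(u)\overline{F(v)}$. Both $\|F\|_2^2$ and $\|F\|_4^4$ are $O(X\log^{O(1)}X)$.

Partition the slopes into intervals $[\vartheta,\vartheta+H/M^2)$. Suppose the slope of $u$ lies in this interval and $|h|\le H$. Then $u$ and $v$ both lie in
\[
\Omega_\vartheta=\{(x,y):|x|\le CM,\ |y-\vartheta x|\le CH/M\}
\]
for a suitable constant $C$. Each $v$ lies in $O(1)$ of these parallelograms. By Minkowski's second theorem, $\Z^2$ has a positively oriented basis $e_i\in L_i^{-1}\Omega_\vartheta$, with $L_1\ge L_2$ and $L_1L_2\asymp H$, such that all lattice points $xe_1+ye_2\in\Omega_\vartheta$ have $x\ll L_1$ and $y\ll L_2$. Call the interval \emph{good} if $L_2\ge D^{1/2}$, and \emph{bad} otherwise.

On a good interval, these coordinates give $h=xy'-x'y$. The weight $V(h/H)$ is a function of $(x/L_1,y/L_2,x'/L_1,y'/L_2)$ with bounded derivatives, so a Fourier series separates its variables at bounded cost. The matrix $e(\theta_0(xy'-x'y))$ is a tensor product of two matrices with the same norm as $(e(\theta_0xy))_{x\ll L_1,\,y\ll L_2}$. By Vinogradov's bilinear estimate, its norm is therefore
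\[
\ll(1+L_2/q)(L_1+q\log q)\ll HD^{-1/2}\log X.
\]
Summing over the good intervals with Cauchy--Schwarz gives an acceptable bound.

On a bad interval, $e_1=(r,s)$ is primitive, with $r\ll MD^{1/2}/H$ and $|s-\vartheta r|\ll D^{1/2}/M$. Hence $r\ne0$ and $s\ll|r|N/M$. Every $u\in\Omega_\vartheta$ has $\det(u,e_1)\ll D^{1/2}$, which leaves $O(D^{1/2}M/|r|)$ choices of $u$ for a given $(r,s)$. So the number of $u$ in bad intervals is $O(MND/H)=O(X/D)$. The restriction of $F$ to them has $\ell^2$ norm $O(X^{1/2}D^{-1/4}\log^{O(1)}X)$.

Each $u$ has $O(H)$ partners $v$ with $0<|h|\le H$. Indeed, if its coordinates have greatest common divisor $d$, then $d\mid h$, and each $h$ occurs $O(d)$ times. Schur's test now handles the bad intervals with $h\ne0$. The terms with $h=0$ contribute $O(X\log^{O(1)}X)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{minor}(i)]
Put $D=W^{1/2}$ and apply Lemma \ref{decomp} with $q_0=1$. Plancherel's identity disposes of the negligible part.

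Suppose $\tilde f$ has Type $d_2$ with $NM_1<D$. For $1\le m\le4D$ and $|\theta-\theta_0|\le1/H$ we have $\|m\theta\|\ge1/(2q)$. Summing over the long variable gives $S_{\varpi\tilde f}(\theta)\ll qX^{o(1)}$. The integral is then at most $HX^{o(1)}$.

In all other cases $\tilde f$ is a convolution of two factors of sizes at least $D$. Let $\varphi\ge0$ be a nonzero smooth function supported on $[-1/10,1/10]$. By Plancherel's identity, the integral is
\[
\ll H^{-2}\int\Big|\sum_n\varpi(n)\tilde f(n)e(\theta_0n)\varphi\Big(\frac{n-x}H\Big)\Big|^2dx.
\]
Replacing $\varpi(n)$ by $\varpi(x)\ll\log X$ costs $O(HX^{o(1)})$. Remove this factor, expand the square and apply Lemma \ref{det}. We obtain $O(XW^{-1/8}\log^{O(1)}X)$, which suffices for large $B$.
\end{proof}

\section{Reduction to a sampling estimate}

Write $\cM$ for the set of primes in $(M,2M]$. We deduce Proposition \ref{minor}(ii) from the following statement.

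\begin{proposition}[Sampling estimate]\label{sample}
Fix a sufficiently small $\eta>0$. Let $M$ be large and $M^{2-o(1)}\le N\le M^{10}$. Let $\Phi$ be smooth and supported on $x\asymp N/M$, with
\[
\Phi^{(j)}\ll_jM^{j(17/10-2\eta)+o(1)}\qquad(j\ge0).
\]
Let $|c_m|\le1$ and $\Theta(x)=|M^{-1}\sum_{m\in\cM}c_m\Phi(x/m)|^2$. Then
\[
\sum_n\Theta(n)=\int\Theta(x)\,dx+O(NM^{-\eta^2/2}).
\]
\end{proposition}

\subsection{Passing to Dirichlet polynomials}
For $1/X\le\beta\ll\Delta\ll1$, the second part of \cite[Corollary 5.3]{MRT} gives
\begin{align*}
\int_{\beta\le|\theta|\le2\beta}|S_f(a/q+\theta)|^2d\theta
&\ll q^{O(1)}\max_{\substack{q=q_0q_1\\ \chi\bmod q_1}}\int_{\Delta\beta X\le|t|\le\beta X/\Delta}|\D[\chi f(q_0\cdot)](\tfrac12+it)|^2dt\\
&\qquad+\Big(\Delta+\frac1{\beta X}\Big)^2X\log^{O(1)}X.
\end{align*}
Take $\Delta$ to be a large negative power of $\log X$. It then suffices to bound the last integral, extended to $\log^CX\le|t|\le X^{9/10-\eps/3}$, by $O(X\log^{-A}X)$. Here $A$ is arbitrary and $C$ is large in terms of $A,B,k$.

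Apply Lemma \ref{decomp}. The negligible part is covered by Lemma \ref{known}(i). Next, smooth $\varpi$ within relative distance $\Delta_1$ of its endpoints. This changes $\varpi\tilde f$ by a function of squared norm $O(\Delta_1^{1/2}X\log^{O(1)}X)$, which is acceptable if $\Delta_1$ is a suitable negative power of $\log X$. The smoothed weight equals $\int\tilde\varpi(u)n^{-iu}du$, with $\tilde\varpi(u)\ll(1+\Delta_1|u|)^{-2}\log X$. The part $|u|>\frac12\log^CX$ is acceptable by Lemma \ref{known}(i). By Minkowski's inequality, and after enlarging $A$, we are left with proving
\begin{equation}\label{mean}
\int_{T\le|t|\le2T}|\D[\chi\tilde f](\tfrac12+it)|^2dt\ll X\log^{-A}X\qquad\big(\tfrac12\log^CX\le T\le X^{9/10-\eps/4}\big).
\end{equation}

For Type $d_2$, bound the polynomial of $\alpha$ trivially, and use Cauchy--Schwarz and Lemma \ref{known}(iii). The integral is
\[
\ll NT(1+M_1/T^2)(1+M_2/T^2)\log^{O_B(1)}X\ll(NT+X/T)\log^{O_B(1)}X,
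\]
which is acceptable.

\subsection{Type II sums}
Write
\[
\mathcal A(t)=\sum_m\frac{a_m}{m^{1+it}},\qquad \mathcal B(t)=\sum_n\frac{b_n}{n^{1+it}},
\]
where $a_m=\chi(m)\alpha(m)(m/M)^{1/2}$ and $b_n=\chi(n)\beta(n)(n/N)^{1/2}$. We must show that $\int_{T\le|t|\le2T}|\mathcal{AB}|^2\ll\log^{-A}X$. If $M\le X^{1/10}$, then $T\le N$, and this follows from parts (i) and (iv) of Lemma \ref{known}.

Suppose $M>X^{1/10}$, and put $\eta=\eps/4$. Since $M\le2X^{1/3}$ and $MN\asymp X/q_0$, we have
\begin{equation}\label{sizes}
M^{2-o(1)}\le N\le M^{10},\qquad T/N\le M^{7/10-2\eta}.
\end{equation}
Let $\psi$ be the second derivative of a nonzero, even, nonnegative smooth function supported on $[-1/2,1/2]$. Then $\hat\psi(t)=\int\psi(v)e^{-itv}dv$ is $\ll\min(|t|,|t|^{-1})$, and it does not vanish for $1\le|t|\le2$. Put $\psi_T(v)=T\psi(Tv)$ and
\[
\nu=\sum_{m\nmid n}\frac{\overline{a_m}b_n}{mn}\delta_{\log(n/m)},\qquad I=\|\nu*\psi_T\|_2^2,\qquad \phi=\nu*\psi_T*\psi_T.
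\]
The transform $\hat\nu$ differs from $\overline{\mathcal A}\mathcal B$ by the terms with $m\mid n$. By Lemma \ref{known}(i), their squared integral over $|t|\le2T$ is at most $X^{o(1)}(T/(MN)+M^{-2})$. So it suffices to bound $I$.

As $m$ is prime, the atoms of $\nu$ are $\gg1/(MN)$ apart. Hence $\phi^{(j)}\ll X^{o(1)}T^j$. By \eqref{sizes}, the function $\Phi(x)=\phi(\log x)$ satisfies the hypotheses of Proposition \ref{sample}.

We have $I=\int\overline\phi\,d\nu$, and restoring the terms $m\mid n$ here costs $O(X^{o(1)}/M)$. Cauchy--Schwarz in $n$, followed by Proposition \ref{sample}, gives
\[
I^2\ll\log^{O(1)}X\Big(\frac1N\int\Big|\sum_m\frac{a_m}m\Phi(x/m)\Big|^2dx+M^{-\eta^2/2}\Big).
\]
Substitute $x=e^v$ and use Plancherel's identity. The first term in the parentheses is
\[
\ll\int|\mathcal A(t)\hat\phi(t)|^2dt\ll I\sup_t|\hat\psi(t/T)\mathcal A(t)|^2.
\]
For large $C$, the supremum is smaller than any prescribed power of $1/\log X$. This follows from the decay of $\hat\psi$ when $|t|\le T^{1/2}$ or $|t|\ge X^2$, and from Lemma \ref{known}(iv) in between. Solving for $I$ proves \eqref{mean}.

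\section{Reduction to an expansion estimate}

From now on $X$ and the divisor functions play no role, and we reuse the letters $H$ and $k$. Set
\begin{equation}\label{par}
H=M^{3/10+\eta},\qquad K=M/H,\qquad Q=M^{1+\eta^2}K^{1/2},\qquad Y=Q/K.
\end{equation}
The letter $q$ ranges over the primes in $(Q,2Q]$. We write $U\la V$ for $U\ll M^{O(\eta^2)}V$, with an absolute constant in the exponent. This absorbs logarithms and divisor bounds.

Fix a smooth real function $w$ supported on $[-1,1]$. Define $w_q$ on $\F_q$ by $w_q(y)=w(Ky/q)$ for $|y|<q/2$. Let $\mu_q\ll1/K$ be its mean on $\F_q^\times$.

\begin{proposition}[Expansion estimate]\label{expand}
For each $q$ and $a\in\F_q^\times$, let $\alpha_{q,a}$ be a function on $\cM$ bounded by $1$. Put
\[
\gamma_{q,a}(m)=\sum_{x\in\cM}\alpha_{q,a}(x)\big(w_q(axm)-\mu_q\big)\qquad(m\in\cM).
\]
Then $\E_q\E_a\|\gamma_{q,a}\|_2\la HM^{1/2-\eta/4}$.
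\end{proposition}

\begin{proof}[Proof of Proposition \ref{sample}, assuming Proposition \ref{expand}]
Choose $w$ with integral $1$ and with vanishing moments of orders $1,\dots,\lceil2/\eta\rceil$. Put $\Pi(x)=K\sum_nw(K(x-n))$. Since $\Theta^{(j)}\ll M^{o(1)}(KM^{-\eta})^j$, Taylor's theorem gives
\[
\sum_n\Theta(n)=\int\Theta(x)\Pi(x)\,dx+O(N/M).
\]
Expand the square in $\Theta$, and put $x=smm'$ in the term $(m,m')$. This shows that $\int\Theta(\Pi-1)=N\int\Psi$, where
\[
\Psi(s)=\frac1{NM^2}\sum_{m,m'\in\cM}mm'c_m\overline{c_{m'}}\,\Phi(sm')\overline{\Phi(sm)}\,\big(\Pi(smm')-1\big).
\]
Let $\Psi^*(s)=\sum_{j\in\Z}\Psi(s+j)$. As $\Psi$ is supported on $s\asymp N/M^2\ge M^{-o(1)}$,
\begin{equation}\label{Psi}
|\Psi^*(s)|\le M^{-2+o(1)}\sup_{|\alpha|,|\beta|\le1}\Big|\sum_{m,m'\in\cM}\alpha(m)\beta(m')\big(\Pi(smm')-1\big)\Big|.
\end{equation}
Majorize $|\Pi|$ by a constant multiple of a Fej\'er kernel of order $\asymp K$. Parseval's identity and the divisor bound then give
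\[
\int_0^1|\Psi^*|^2\le M^{o(1)}(1+K/M^2)\le M^{o(1)}.
\]

Let $\hat\Psi(l)=\int\Psi(s)e(-ls)\,ds$. We have $\Psi^{(j)}\ll_jM^{O(1)}(KM^2)^j$. So the coefficients with $|l|>L:=KM^{2+\eta^2/2}$ have total size $O(1/M)$. Since $L<Q^2$, each $0<|l|\le L$ is divisible by at most one $q$. By Cauchy--Schwarz,
\[
\E_q\E_{a\in\F_q}\Psi^*(a/q)=\E_q\sum_{q\mid l}\hat\Psi(l)=\int\Psi+O\big(M^{o(1)}L^{1/2}/Q\big).
\]
The error is $O(M^{-3\eta^2/4+o(1)})$.

On the left, $a=0$ contributes at most $M^{o(1)}K/Q$. For $a\ne0$ we have $\Pi(amm'/q)=Kw_q(amm')$, and $K\mu_q=1+O(K/Q)$. So \eqref{Psi} and Proposition \ref{expand} show that the left side is
\[
\la KM^{-2}\cdot M^{1/2}\cdot HM^{1/2-\eta/4}+K/Q\la M^{-\eta/4}.
\]
Hence $\int\Psi\ll M^{-\eta^2/2}$.
\end{proof}

\section{Proof of Proposition \ref{expand}}

Put $P=M^{1/5}$, $J=\lfloor Q/(16MP)\rfloor$ and $G=JH$. Up to factors $M^{O(\eta^2)}$, the parameters have the following sizes:
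\begin{equation}\label{table}
\begin{array}{c|ccccc}
&H&Q&Y&J&G\\\hline
\log_M&0.3+\eta&1.35-\eta/2&0.65+\eta/2&0.15-\eta/2&0.45+\eta/2
\end{array}
\end{equation}
In particular $Y^2=o(Q)$, $JY=o(M)$ and $G^2=o(M)$. Also $MY/Q=H$, $M^2/Q\le Y$ and $Y/J\asymp HP$.

Call $m\in\cM$ a \emph{neighbour} of $\xi\in\F_q^\times$ if $\xi m$ is congruent to an integer $y\in[-2Y,2Y]$. Distinct neighbours give non-proportional vectors $(m,y)$, since $m$ is prime and $0<|y|<m$. Ordered pairs of distinct primes are also pairwise non-proportional. Lemma \ref{lat}(i) therefore gives two facts.
\begin{enumerate}
\item[(a)] Each $\xi\in\F_q^\times$ has $O(H)$ neighbours.
\item[(b)] Each $r\in\F_q^\times$ equals $m/m'$ for $O(M^2/Q)$ pairs of distinct $m,m'\in\cM$.
\end{enumerate}

A \emph{cycle} consists of a prime $q$ and triples $(m_i,k_i,\xi_i)$, $i\in\Z/4\Z$, subject to the following conditions:
\begin{itemize}
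\item $\xi_i\in\F_q^\times$, and $m_i\ne m_{i+1}$ are both neighbours of $\xi_i$;
\item $k_i\in\Z$, $0<|k_i|<J$ and $\sum_ik_i\xi_i=0$.
\end{itemize}
The arithmetic input is the following bound, proved in Section \ref{count-sec}.

\begin{proposition}[Cycle count]\label{count}
The number of cycles is $\la M^2G^5H$.
\end{proposition}

We now drop the subscript $q$ from $\gamma_{q,a}$. For $\xi\in\F_q^\times$ put
\[
v_\xi=(w_q(\xi m))_{m\in\cM},\qquad v_\xi^\circ=v_\xi-\mu_q\mathbf 1.
\]
A tilde on a vector denotes its orthogonal projection onto $\mathbf 1^\perp$. By (a), the entries of $\gamma_a$ and $\tilde\gamma_a$ are $O(H)$, and $\|\tilde v_\xi\|_2^2\ll H$.

\subsection{The zero frequency}
We first study the matrices
\[
\cE^\circ=\sum_\xi v_\xi^\circ(v_\xi^\circ)^T,\qquad \cE=\sum_\xi\tilde v_\xi\tilde v_\xi^{\,T}.
\]
For non-principal $\chi$ modulo $q$, put $U_\chi=Y^{-1}|\sum_yw_q(y)\chi(y)|^2$. Partial summation gives
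\[
\sum_yw_q(y)\chi(y)\ll\frac1Y\int_0^{2Y}\Big|\sum_{1\le y\le t}\chi(y)\Big|\,dt.
\]
Apply H\"older's inequality, and then Lemma \ref{known}(ii) to the fourth power of the inner sum. As $Y^4\le Q^2$, we get $\E_q\E_\chi U_\chi^4\la1$. The primes $q$ with $\E_\chi U_\chi^4>M^\eta$ thus form a proportion $\la M^{-\eta}$. The trivial bound $\|\gamma_a\|_2\ll HM^{1/2}$ suffices for them, so we discard them.

Plancherel's identity on $\F_q^\times$ gives
\[
\langle\cE^\circ\beta,\beta\rangle=\frac Y{q-1}\sum_{\chi\ne\chi_0}U_\chi\Big|\sum_m\beta(m)\overline\chi(m)\Big|^2.
\]
Hence, for $t\ge1$, we have $\cE^\circ\le\frac12tY+Y\mathcal F$ as quadratic forms. Here $\mathcal F$ has entries $F(m/m')$, with $F=(q-1)^{-1}\sum_{U_\chi>t/2}U_\chi\chi$. By (b),
\[
\tr\mathcal F^2\ll M|F(1)|^2+\frac{M^2}Q\sum_r|F(r)|^2\ll M^{1+2\eta}t^{-6}+M^\eta Yt^{-2}.
\]
The number of eigenvalues of $\cE^\circ$ above $tY$ is at most $4t^{-2}\tr\mathcal F^2$. So for $t\ge M^{1/10}$,
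\begin{equation}\label{eig}
\#\{\text{eigenvalues of }\cE^\circ\text{ above }tY\}\ll M^{2\eta}Yt^{-4}.
\end{equation}
The same bound holds for $\cE$, which is a compression of $\cE^\circ$.

In particular the operator norm of $\cE^\circ$ is $O(M^{\eta/2}Y^{5/4})$. By Cauchy--Schwarz and \eqref{table},
\[
\E_a\|\gamma_a-\tilde\gamma_a\|_2^2\le\sum_{x\in\cM}\E_a|\langle v_{ax}^\circ,\mathbf 1\rangle|^2\ll\frac{M^2}Q\,M^{\eta/2}Y^{5/4}\ll H^2M^{9/10}.
\]
It therefore suffices to bound $\tilde\gamma_a=\sum_x\alpha_{q,a}(x)\tilde v_{ax}$.

Let $\cR$ be the part of $\cE$ belonging to the eigenvalues above $M^{1/10}Y$. Then $\cR\cE=\cR^2$, and \eqref{eig} gives $\tr\cR^4\la M^{2\eta}Y^5$. Treat the terms $x=x'$ by (a) and the other terms by (b). This gives
\begin{align*}
\E_a\sum_{x,x'\in\cM}|\langle\cR\tilde v_{ax},\tilde v_{ax'}\rangle|^2
&\ll\frac{MH}Q\sum_\xi\|\cR\tilde v_\xi\|_2^2+\frac{M^2}{Q^2}\sum_{\xi,\xi'}|\langle\cR\tilde v_\xi,\tilde v_{\xi'}\rangle|^2\\
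&=\frac{H^2}Y\tr\cR^3+\frac{H^2}{Y^2}\tr\cR^4\la M^{2\eta}H^2Y^3.
\end{align*}
So $\E_a\langle\cR\tilde\gamma_a,\tilde\gamma_a\rangle\la M^{1+\eta}HY^{3/2}$ by Cauchy--Schwarz. Since $\cE\le M^{1/10}Y+\cR$, we conclude from \eqref{table} that
\begin{equation}\label{zero}
\E_a\langle\cE\tilde\gamma_a,\tilde\gamma_a\rangle\la M^{11/10}H^2Y.
\end{equation}

\subsection{Amplification}
Let $p$ range over the primes in $(P,2P]$, and fix $b\in\F_q^\times$. The products $px$ with $x\in\cM$ are distinct and at most $4MP$. On this range the nonnegative kernel
\[
\mathcal K(x)=\frac1J\sum_{|k|<J}\Big(1-\frac{|k|}J\Big)e(kx/q)
\]
is $\gg1$. So for $\beta\perp\mathbf 1$, Cauchy--Schwarz gives
\begin{align}
\sum_p|\langle\tilde\gamma_{bp},\beta\rangle|^2
&\ll M\sum_{\xi\in\F_q^\times}\mathcal K(\xi/b)|\langle v_\xi,\beta\rangle|^2\notag\\
&\le M\big\langle(J^{-1}\cE+\D_b+\cN_b)\beta,\beta\big\rangle.\label{amp}
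\end{align}
Here $\D_b$ is the diagonal part of $\sum_\xi\mathcal K(\xi/b)v_\xi v_\xi^T$, and $\cN_b$ is the off-diagonal part of the real symmetric matrix
\[
\frac1J\sum_{0<|k|<J}\Big(1-\frac{|k|}J\Big)\sum_\xi e\Big(\frac{kb^{-1}\xi}q\Big)v_\xi v_\xi^T.
\]
Since $\mathcal K$ has mean $1/J$,
\begin{equation}\label{diag}
\E_b\tr\D_b\ll MY/J\ll MHP.
\end{equation}
Next expand $\tr\cN_b^4$. This trace is nonnegative for every value of $b^{-1}\in\F_q$, including $0$. Summing over all these values detects the condition $\sum k_i\xi_i=0$. Proposition \ref{count} then gives
\begin{equation}\label{trace}
\E_q\E_b\tr\cN_b^4\la\frac{M^2G^5H}{QJ^4}\le\frac{MH^6}P=PH^8M^{-2\eta}.
\end{equation}

Put $\cS=\sum_p\tilde\gamma_{bp}\tilde\gamma_{bp}^*$. This matrix has rank at most $P$, so H\"older's inequality for Schatten norms gives
\[
|\tr(\cN_b\cS)|\le P^{1/4}(\tr\cN_b^4)^{1/4}(\tr\cS^2)^{1/2}.
\]
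Apply \eqref{amp} with $\beta$ running over the vectors $\tilde\gamma_{bp}$, and sum. The left side becomes $\tr\cS^2$. Solving the resulting inequality, we find
\[
\sum_p\|\tilde\gamma_{bp}\|_2^4\le\tr\cS^2\ll\frac MJ\sum_p\langle\cE\tilde\gamma_{bp},\tilde\gamma_{bp}\rangle+MPH^2\tr\D_b+M^2(P\tr\cN_b^4)^{1/2}.
\]
Average over $b$ and $q$, and divide by the number of $p$. By \eqref{zero}, \eqref{diag} and \eqref{trace},
\[
\E_q\E_a\|\tilde\gamma_a\|_2^4\la M^{21/10}H^3P+M^2H^3P+M^{2-\eta}H^4\la M^{2-\eta}H^4.
\]
This proves Proposition \ref{expand}.

\section{Counting cycles}\label{count-sec}

It remains to prove Proposition \ref{count}. By \eqref{table}, the target $M^2G^5H$ is $M^{4.55+3.5\eta}$, up to $M^{O(\eta^2)}$.

Given a cycle, let $y_i\equiv\xi_im_i$ and $y_i'\equiv\xi_im_{i+1}$ be the nonzero residues in $[-2Y,2Y]$. Then
\begin{equation}\label{edge}
y_i'm_i-y_im_{i+1}=h_iq,\qquad 0<|h_i|\le8H.
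\end{equation}
Here $h_i\ne0$ because $m_i\nmid y_i$.

\subsection{Degenerate cycles}
Suppose first that $m_2=m_4$. The case $m_1=m_3$ is the same after a cyclic shift. Multiplying $\sum k_i\xi_i=0$ by $m_2$ gives a congruence modulo $q$, which must be an equality since $JY=o(Q)$. Thus
\[
Z:=k_1y_1'+k_4y_4=-(k_2y_2+k_3y_3').
\]

If $Z=0$, choose $q,m_2,k_1,y_1',k_2,y_2$. The divisor bound then accounts for $k_4,y_4,k_3,y_3'$, and hence for all the $\xi_i$. By (a), there are $O(H^2)$ choices of $m_1,m_3$. The total is $\la QM(JYH)^2\la M^{4.55+1.5\eta}$.

Suppose $Z\ne0$. Modulo $q$ we have $y_1/y_1'=m_1/m_2=y_4'/y_4$. As $Y^2=o(Q)$, this forces $y_1y_4=y_1'y_4'$. So there are $\la Y^2$ choices of these four integers. For each $q$ there are then $O(M^2/Q)$ choices of $m_1,m_2$, by (b). Now choose the $k_i$ and $h_2,h_3$. Reducing \eqref{edge} modulo $m_2$ gives
\[
Zm_3\equiv(k_2h_2-k_3h_3)q\pmod{m_2}.
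\]
Since $0<|Z|<M$, this leaves $O(1)$ choices of $m_3$, and \eqref{edge} then determines $y_2,y_3'$. The total is $\la Y^2M^2J^4H^2\la M^{4.5+\eta}$.

Finally, suppose that $k_i\xi_i+k_{i+1}\xi_{i+1}=0$ for every $i$. Then $q$, $\xi_1$ and the $k_i$ determine all the $\xi_i$. By (a), there are $O(Q^2J^4H^4)\la M^{4.5+\eta}$ such cycles.

All three bounds are acceptable. After a cyclic shift, we may assume from now on that the $m_i$ are distinct and $k_1\xi_1+k_2\xi_2\ne0$.

\subsection{A family of quadrics}
The remaining cycles will be counted using the following lemma.

\begin{lemma}\label{quadric}
The equation
\begin{equation}\label{quad}
g_0m_1m_3+g_5m_2m_4-g_1m_3m_4+g_2m_1m_4-g_3m_1m_2+g_4m_2m_3=0
\end{equation}
has $\la M^2G^5$ solutions in distinct $m_1,\dots,m_4\in\cM$ and integers $g_0,\dots,g_5\ll G$ with $g_1g_2g_3g_4\ne0$.
\end{lemma}

\begin{proof}
Put $\mathbf m=(m_1,m_2,m_4)$, $\mathbf g=(g_0,g_4,-g_1)$, $L=\mathbf g\cdot\mathbf m$ and
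\[
F(x_1,x_2,x_4)=g_5x_2x_4+g_2x_1x_4-g_3x_1x_2.
\]
The equation reads $m_3L+F(\mathbf m)=0$. Since $m_2\nmid F(\mathbf m)$, we have $L\ne0$. There are $O(G^3)$ forms $F$.

Let $\rho(\mathbf m)$ count the nonzero integer vectors $\mathbf c\perp\mathbf m$ with $|\mathbf c|\le C_0G$, for a large constant $C_0$. Given $\mathbf m$ and $F$, there are $O(1)$ choices of the prime $m_3\mid F(\mathbf m)$, and then at most $1+\rho(\mathbf m)$ choices of $\mathbf g$. By Lemma \ref{lat}(ii), $\sum_{\mathbf m}\rho(\mathbf m)\la M^2G^2$. So there are $\la M^2G^5$ solutions with $\rho(\mathbf m)\ge1$.

Now suppose $\rho(\mathbf m)=0$. The lattice $\Z^3\cap\mathbf m^\perp$ has determinant $\asymp M$ and no nonzero vector shorter than $G$. It therefore has a reduced basis of vectors of length $O(M/G)$. Put $R=C_1M/G$, with $C_1$ a large constant.

The form $F$ does not vanish identically on $\mathbf g^\perp$. Otherwise $F(\mathbf x)$ would be $\mathbf g\cdot\mathbf x$ times a linear form. Comparing the coefficients of $x_2^2$, $x_4^2$ and $x_1x_4$ shows that this linear form is $-g_2x_1/g_1$. The equation would then give $g_1m_3=g_2m_1$, which is impossible as $m_1\nmid g_1$.

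Since $L\ne0$, the map $\mathbf c\mapsto\mathbf c\times\mathbf g$ carries the plane $\mathbf m^\perp$ onto the plane $\mathbf g^\perp$. So $F(\mathbf c\times\mathbf g)$ is a nonzero quadratic form on $\mathbf m^\perp$. Using the reduced basis, we find $\gg R^2/M$ integer vectors $\mathbf c$ with
\begin{equation}\label{slice}
\mathbf c\perp\mathbf m,\qquad|\mathbf c|\le R,\qquad F(\mathbf c\times\mathbf g)\ne0.
\end{equation}
It thus suffices to show that there are $\la MR^2G^5$ pairs consisting of a solution and a vector satisfying \eqref{slice}.

Fix $F,\mathbf g,\mathbf c$, and put $\mathbf d=\mathbf c\times\mathbf g$. We have $\mathbf m\times\mathbf d=L\mathbf c$. As $\mathbf m$ is primitive, $\mathbf d$ is congruent modulo $L$ to a multiple of $\mathbf m$. Since $L\mid F(\mathbf m)$, it follows that $L$ divides the nonzero integer $F(\mathbf d)$. So there are $\la1$ choices of $L$.

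Let $\mathbf r$ be a primitive vector parallel to $\mathbf d$, so that $|\mathbf r|\ll RG\ll M$. The conditions $\mathbf c\cdot\mathbf m=0$ and $\mathbf g\cdot\mathbf m=L$ leave $O(M/|\mathbf r|)$ choices of $\mathbf m$. Then $m_3$ is determined.

In a dyadic range $|\mathbf r|\asymp E$ there are $\la E^2G^2$ pairs $(\mathbf r,\mathbf g)$, by Lemma \ref{lat}(ii). The lattice $\Z^3\cap\mathbf r^\perp$ has determinant $|\mathbf r|$ and contains the independent vectors $\mathbf c,\mathbf g$ of length at most $R$. By Lemma \ref{lat}(i), there are $O(R^2/E)$ choices of $\mathbf c$. The total is
\[
\la G^3\cdot E^2G^2\cdot\frac{R^2}E\cdot\frac ME=MR^2G^5.\qedhere
\]
\end{proof}

\subsection{The remaining cycles}
For $j=2,4$ put $U_j=k_{j-1}y_{j-1}'+k_jy_j$. This is congruent to $m_j(k_{j-1}\xi_{j-1}+k_j\xi_j)$ modulo $q$. Hence
\begin{equation}\label{chord}
U_2m_4+U_4m_2=g_0q,\qquad g_0\ll G.
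\end{equation}
We have $g_0\ne0$, because $0<|U_2|<M$.

Reduce \eqref{edge} and \eqref{chord} modulo $m_j$, and eliminate $q$. Writing $(k,h,k',h')$ for $(k_{j-1},h_{j-1},k_j,h_j)$, and $(y,y')$ for $(y_{j-1}',y_j)$, we obtain
\begin{align}
\frac{g_0}{m_{j+2}}&\equiv\frac{kh}{m_{j-1}}-\frac{k'h'}{m_{j+1}}\pmod{m_j},\label{star}\\
h'm_{j-1}y+hm_{j+1}y'&\equiv0\pmod{m_j}.\label{vlat}
\end{align}

Fix $\mathbf p=(m_1,\dots,m_4,g_0)$. Let $\Sigma_j$ be the set of solutions $\sigma=(k,h,k',h')$ of \eqref{star} in nonzero integers with $|k|,|k'|<J$ and $|h|,|h'|\le8H$. For $\sigma\in\Sigma_j$, let $\mathcal V_\sigma$ be the set of solutions of \eqref{vlat} in nonzero integers $y,y'\in[-2Y,2Y]$. On $\mathcal V_\sigma$ we have
\[
U_\sigma(y,y'):=ky+k'y'\equiv\frac{g_0m_{j-1}}{hm_{j+2}}\,y\pmod{m_j},
\]
so $U_\sigma$ is injective. Let $E(\sigma)$ count the ordered pairs in $\mathcal V_\sigma$ whose values of $U_\sigma$ agree modulo $g_0$.

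A cycle is determined by $\mathbf p$, elements $\sigma\in\Sigma_2$ and $\sigma'\in\Sigma_4$, and one point of each of $\mathcal V_\sigma$ and $\mathcal V_{\sigma'}$. Indeed, \eqref{chord} then gives $q$. The two points must satisfy $g_0\mid U_2m_4+U_4m_2$, and $g_0$ is coprime to $m_2m_4$. By Cauchy--Schwarz, there are at most $(E(\sigma)E(\sigma'))^{1/2}$ such pairs of points.

Call $\mathbf p$ \emph{admissible} if $\Sigma_2$ and $\Sigma_4$ are both nonempty. Apply Cauchy--Schwarz again, and use the symmetry $i\mapsto i+2$. The number of remaining cycles is
\begin{equation}\label{CS}
\ll\sum_{\mathbf p\text{ admissible}}|\Sigma_4|\sum_{\sigma\in\Sigma_4}E(\sigma).
\end{equation}

For a triple $\mathbf t=(m_1,m_3,m_4)$ of distinct primes, consider the lattice
\[
\Gamma=\{(u,u')\in\Z^2:um_1\equiv u'm_3\pmod{m_4}\}.
\]
Let $\lambda\ll M^{1/2}$ be the length of its shortest nonzero vector. For $1\le E\ll M^{1/2}$ there are $O(M^2E^2)$ triples with $\lambda\le E$. To see this, choose $u,u',m_1,m_3$, and note that $m_4$ divides $um_1-u'm_3\ne0$. Consequently
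\begin{equation}\label{mom}
\sum_{\mathbf t}\frac1\lambda\ll M^{5/2},\qquad\sum_{\mathbf t}\frac1{\lambda^2}\la M^2,\qquad\sum_{\mathbf t:\lambda\le G}\frac G\lambda\ll M^2G^2.
\end{equation}
By \eqref{star}, the vectors $(kh,k'h')$ with $\sigma\in\Sigma_4$ lie in one coset of $\Gamma$. So Lemma \ref{lat}(i) and the divisor bound give $|\Sigma_4|\la1+G/\lambda$.

The number $\ell=|\mathcal V_\sigma|$ depends only on $\mathbf t,h,h'$. Put $\ell_0=C_2Y^2/M$ for a large constant $C_2$, so that $H\le\ell_0\la H$. If $\ell>\ell_0$, then $\mathcal V_\sigma$ lies on a line through the origin, by Lemma \ref{lat}(i). If moreover $\ell\asymp R$, then $R\ll Y$, and $\mathcal V_\sigma$ contains a point $(y,y')$ of length $O(Y/R)$. This gives a vector $(hy',-h'y)\in\Gamma$ with nonzero coordinates and length $O(HY/R)$. The number of such pairs $(h,h')$ is therefore
\[
\la\frac{HY}{R\lambda}+\frac{H^2Y^2}{R^2M}.
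\]
Sum over dyadic $R$, using $G\le\min(Y,H^2)$. For each $\mathbf t$ we obtain
\begin{equation}\label{skew}
\sum_{h,h'}\big(\ell^2+G\ell\,1_{\ell>\ell_0}\big)\la H^4+HY^2/\lambda.
\end{equation}

We now estimate \eqref{CS}. Write $E(\sigma)=\ell+E'(\sigma)$, where $E'(\sigma)$ counts pairs of distinct points. Given $\mathbf t$, $\sigma$ and $g_0$, the congruence \eqref{star} leaves $O(1)$ choices of $m_2$. For a pair counted by $E'(\sigma)$, the integer $g_0$ divides a nonzero difference of values of $U_\sigma$. So the sum of $E'(\sigma)$ over $g_0$ and $m_2$ is $\la\ell^2$.

By \eqref{skew}, \eqref{mom} and $G\le M^{1/2}$, the terms $E'(\sigma)$ and $\ell\,1_{\ell>\ell_0}$ together contribute
\[
\la J^2\sum_{\mathbf t}\Big(1+\frac G\lambda\Big)\Big(H^4+\frac{HY^2}\lambda\Big)\la J^2\big(M^3H^4+HY^2M^{5/2}\big)\la M^{4.5+3\eta}.
\]
This is acceptable. What is left of \eqref{CS} is
\[
\la H\sum_{\mathbf p\text{ admissible}}\ \sum_{\sigma\in\Sigma_4}\Big(1+\frac G\lambda\Big).
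\]

The triples with $\lambda\le G$ contribute $\la H\cdot G^3\cdot M^2G^2$. This follows from \eqref{mom}, since there are $O(G^3)$ choices of $\sigma$ and $g_0$.

For the other triples the summand is at most $2$. Pair $\sigma$ with any element of $\Sigma_2$, and put $g_i=k_ih_i$ for $1\le i\le4$. The two congruences \eqref{star} say that
\[
g_0m_1m_3-g_1m_3m_4+g_2m_1m_4-g_3m_1m_2+g_4m_2m_3
\]
is divisible by $m_2m_4$. So \eqref{quad} holds for some $g_5\ll G$. By the divisor bound, each solution of \eqref{quad} arises from $\la1$ pairs $(\mathbf p,\sigma)$. Lemma \ref{quadric} now bounds this last contribution by $\la HM^2G^5$.

This proves Proposition \ref{count}, and with it Theorem \ref{main} and Corollary \ref{short}.

\end{document}
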